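\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newcommand*{\dd}{\mathop{}\!\mathrm{d}}
\newcommand*{\ox}{\overline{x}}
\newcommand*{\oy}{\overline{y}}
\newcommand*{\oz}{\overline{z}}
\newcommand*{\op}{\overline{p}}
\newcommand*{\oq}{\overline{q}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\HH}{\mathcal{H}^{n+1}_{p_s}}
\newcommand*{\DD}{\mathcal{D}}
\newcommand*{\Gam}{\Gamma_{\Theta^s}}
\newcommand*{\wK}{\widetilde{K}}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{On the Painlev\'e problem for Lipschitz caloric functions}
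\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no notion of rectifiability, and more generally no family of measures, characterizes the removable sets for Lipschitz solutions of the classical or fractional heat equation. This disproves the parabolic Vitushkin conjecture of Mateu, Prat and Tolsa. We also show that, up to null sets of any given measure, removability is governed by the $L^2$ boundedness of the caloric Riesz transform.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

This paper is about the description of the compact sets that are removable for Lipschitz solutions of the heat equation. Our starting point is the work of Hern\'andez, Mateu and Prat \cite{HMP}, who solve the corresponding problem when the gradient of the solution belongs to a parabolic BMO or H\"older space. They introduced these conditions as variants of the Lipschitz condition of Mateu, Prat and Tolsa \cite{MPT}. We shall see that in the Lipschitz case no description of the same nature exists.

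Let $n\geq 1$ and $s\in(1/2,1]$. On $\R^{n+1}$, with points $\ox=(x,t)\in\R^n\times\R$, consider the operator
\[
\Theta^s:=(-\Delta_x)^s+\partial_t,
\]
which is the heat operator if $s=1$, and let $P_s$ be its fundamental solution. Balls, the BMO norm $\|\cdot\|_{\ast,p_s}$ and the Hausdorff measure $\HH$ are those of the $s$-parabolic distance, given by the norm
\[
|\ox|_{p_s}:=\max\big\{|x|,|t|^{\frac1{2s}}\big\}.
\]
A compact set $E$ is \textit{removable} if, for every open set $\Omega$, each function $f$ with
\[
\|\nabla_xf\|_\infty<\infty,\qquad \|\partial_t^{\frac1{2s}}f\|_{\ast,p_s}<\infty
\]
that solves $\Theta^sf=0$ in $\Omega\setminus E$ also does so in $\Omega$. By \cite{MPT} for $s=1$, and \cite{H1} for $s<1$, this happens precisely when the \textit{Lipschitz caloric capacity}
\[
\Gam(E):=\sup|\langle T,1\rangle|
\]
vanishes. Here $T$ ranges over the real distributions supported on $E$ such that
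\begin{equation}
\label{eq1.1}
\|\nabla_xP_s\ast T\|_\infty\leq1,\qquad \|\partial_t^{\frac1{2s}}P_s\ast T\|_{\ast,p_s}\leq1.
\end{equation}
We say that $E$ is \textit{removable for the adjoint equation} if its image under $(x,t)\mapsto(x,-t)$ is removable.

If the first norm in \eqref{eq1.1} is replaced by a BMO norm, the removable sets are exactly those with $\HH(E)=0$ \cite{HMP}. For $\Gam$ the first case to understand is therefore $0<\HH(E)<\infty$. The elliptic analogue of this case is settled. By David's proof of Vitushkin's conjecture \cite{D}, and by the theorem of Nazarov, Tolsa and Volberg \cite{NToV} for Lipschitz harmonic functions, a set of finite critical measure is removable if and only if it is purely unrectifiable.

For the heat equation, Mateu, Prat and Tolsa proved that subsets of positive measure of regular Lip$(1,1/2)$ graphs are not removable, whereas a certain self-similar Cantor set is. They predicted that removability should be equivalent to parabolic pure unrectifiability ``in some sense'', leaving the choice of the rectifiable sets open (see \cite{Ma,BGHH} for different notions). As a first step they proposed to show that every non-removable set carries a measure for which the singular integral with kernel $\nabla_xP_1$ is bounded in $L^2$. They also asked whether the heat equation and its adjoint have the same removable sets. Later results were consistent with this picture. Hern\'andez \cite{H2} found that on corner-like Cantor sets $\Gam$ behaves like its elliptic counterpart. Mart\'in-Ag\"uera and Prat \cite{MAP} showed that the capacity for \textit{bounded} solutions is subadditive and invariant under time reversal.

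Our main result shows that the prediction and the proposed first step are false, and answers the question in the negative. Recall that $E$ is \textit{uniformly disconnected} if there is $c>0$ such that, for $\ox\in E$ and $0<r\leq\operatorname{diam}E$, some $A\subset E$ satisfies $\ox\in A\subset B(\ox,r)$ and $\operatorname{dist}(A,E\setminus A)\geq cr$.

\begin{thm*}
Let $n\geq1$ and $s\in(1/2,1]$. There is a uniformly disconnected compact set $E\subset\R^{n+1}$ with $0<\HH(E)<\infty$ such that:
\begin{enumerate}
\item[1.] $E$ is not removable.
\item[2.] $E$ is removable for the adjoint equation.
\item[3.] Every finite measure on $E$ is concentrated on a countable union of removable compact subsets of $E$. In particular, $E$ is the union of an $\HH$-null set and countably many removable compact sets.
\end{enumerate}
\end{thm*}

The third property means that the conjecture cannot be repaired by changing the definition of rectifiability.

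\begin{cor*}
There is no family $\mathcal R$ of subsets of $\R^{n+1}$ such that the equivalence
\[
F\text{ is removable}\iff\HH(F\cap\Sigma)=0\ \text{ for all }\Sigma\in\mathcal R
\]
holds for all compact $F$ with $\HH(F)<\infty$. Nor is there a family $\mathcal M$ of Radon measures such that, for the same sets,
\[
F\text{ is removable}\iff\sigma(F)=0\ \text{ for all }\sigma\in\mathcal M.
\]
\end{cor*}

The second statement excludes any criterion of the form ``$F$ is non-removable if and only if it carries a non-zero measure of a certain class'', as long as the class is stable under restriction to subsets. Tolsa's solution of the Painlev\'e problem through curvature \cite{T} has this form. So do the theorem of D\k{a}browski and Tolsa for Lipschitz harmonic functions \cite{DT} and, by Frostman's lemma, the characterizations of \cite{HMP}.

Our second result identifies the part of the program of \cite{MPT} that is true. Call a finite, compactly supported measure $\mu$ a \textit{Calder\'on--Zygmund measure} if $\mu(B(\ox,r))\leq Cr^{n+1}$ for all balls, and the truncated caloric Riesz transforms
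\[
f\longmapsto\int_{|\ox-\oy|_{p_s}>r}\nabla_xP_s(\ox-\oy)f(\oy)\dd\mu(\oy)
\]
are bounded in $L^2(\mu)$ uniformly in $r>0$.

\begin{thm*}
Let $n\geq1$, $s\in(1/2,1]$, and let $\mu$ be any finite measure in $\R^{n+1}$ with compact support. The following are equivalent:
\begin{enumerate}
\item[1.] $\mu$ is concentrated on a countable union of removable compact sets.
\item[2.] The same holds for the adjoint equation.
\item[3.] There is no Borel set $A$ with $\mu(A)>0$ such that $\mu|_A$ is a Calder\'on--Zygmund measure.
\end{enumerate}
\end{thm*}

Thus, modulo null sets, the Painlev\'e problem is exactly the parabolic David--Semmes problem of describing Calder\'on--Zygmund measures. We do not solve the latter; recent progress on it for Ahlfors regular sets can be found in \cite{HJ,Ho,HHM}. The $Tb$ theorem of \cite{Fe} also produces $L^2$ bounds on subsets for kernels that are not antisymmetric, but from assumptions on both the operator and its adjoint. Condition \textit{1} above involves only one of the two.

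Let us explain the construction. For an antisymmetric kernel, the field generated by a measure has mean zero with respect to that measure. On a Cantor set it then evolves from scale to scale as a martingale, which cannot remain bounded unless its increments die out. The kernel $\nabla_xP_s$ is not antisymmetric, as was stressed in \cite{MPT}: an earlier mass acts on a later one and receives no reaction. Consequently, by splitting a mass into two clouds at different times, we can give the mean increment of the field any direction we like. At each step we point it against the field accumulated so far. We also lower the density wherever the field approaches a fixed threshold, so that it never gets there. Lowering the density increases the Hausdorff measure, but the restoring drift makes this so infrequent that the measure stays finite.

The paper is organized as follows. In \S\ref{sec2} we collect the known results that we use. The set $E$ is built in \S\ref{sec3}, and the potentials of measures supported on it are studied in \S\ref{sec4}. In \S\ref{sec5} we turn to the capacity of arbitrary sets and prove the two theorems and the corollary.

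\textit{About the notation}: $A\lesssim B$ stands for $A\leq CB$, and $A\approx B$ for $A\lesssim B\lesssim A$. Constants depend only on $n$ and $s$ unless a subscript or the context says otherwise. Measures are Borel, and positive unless called signed.

\section{Basic notation and known estimates}
\label{sec2}

We fix $n\geq1$ and $s\in(1/2,1]$, and put
\[
d:=n+1,\qquad D:=n+2s>d,\qquad \delta_\lambda(x,t):=(\lambda x,\lambda^{2s}t).
\]
For points of $\R^{n+1}$ we abbreviate $|\ox|:=|\ox|_{p_s}$, which satisfies the triangle inequality. Balls are closed, and $\lambda B$ is the ball concentric with $B$ and of $\lambda$ times its radius. A measure has \textit{$d$-growth} if $\mu(B(\ox,r))\leq Cr^d$ for all balls.

The functions $P_s(\cdot,t)$, $t>0$, form a convolution semigroup of probability densities, and $P_s=0$ for $t\leq0$. The kernel $K:=\nabla_xP_s$ satisfies $K\circ\delta_\lambda=\lambda^{-d}K$ and
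\begin{equation}
\label{eq2.1}
K(x,t)=-x\,k(|x|,t),\qquad\text{where $k>0$ if $t>0$, and $k=0$ if $t\leq0$.}
\end{equation}
Moreover, for $\ox\neq0$ and $|\ox-\ox'|\leq|\ox|/2$,
\begin{equation}
\label{eq2.2}
|K(\ox)|\lesssim\frac1{|\ox|^{d}},\qquad |K(\ox)-K(\ox')|\lesssim\frac{|\ox-\ox'|}{|\ox|^{d+1}}.
\end{equation}
See \cite[Lemma 2.1 and Theorem 2.2]{HMP}, and \cite[Lemma 5.4]{MPT} for $s=1$. Since $d<D$, the kernel is locally integrable. We shall also need
\[
\wK(x,t):=K(x,-t)=-K(-x,-t),\qquad H:=K+\wK.
\]
Both satisfy \eqref{eq2.2}. The first is the kernel of the adjoint equation, and the second is antisymmetric.

The following lemma is contained in \cite[Lemma 4.2, Lemma 5.1 and Theorem 5.2]{HMP}.

\begin{lem}
\label{lem2.1}
The following hold:
\begin{enumerate}
\item[1.] If $\mu$ is a finite measure with $d$-growth and constant $1$, then $\|\partial_t^{\frac1{2s}}P_s\ast\mu\|_{\ast,p_s}\lesssim1$.
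\item[2.] Let $T$ be supported on a compact set $F$ and satisfy \eqref{eq1.1}. For each $\phi\in\mathcal C_c^\infty(\R^{n+1})$,
\[
\big|\big\langle T,\phi\big(\delta_{1/r}(\cdot-\ox)\big)\big\rangle\big|\lesssim_\phi r^d,\qquad \ox\in\R^{n+1},\ r>0.
\]
If $\HH(F)<\infty$, then $T$ is a finite signed measure.
\end{enumerate}
\end{lem}

We also use non-homogeneous Calder\'on--Zygmund theory in the $s$-parabolic metric, which is separable and geometrically doubling.

\begin{lem}
\label{lem2.2}
Let $\mu$ be a finite measure with $d$-growth, and $L$ a bounded continuous kernel satisfying \eqref{eq2.2}. The following are equivalent:
\begin{enumerate}
\item[1.] $f\mapsto L\ast(f\mu)$ is bounded in $L^2(\mu)$.
\item[2.] $\mu(\{|L\ast\nu|>1\})\leq C\|\nu\|$ for every finite signed measure $\nu$.
\item[3.] The last inequality holds for all $\nu=f\mu$ with $f\in L^1(\mu)$.
\end{enumerate}
Each bound depends only on any of the others, on the growth constant and on the constants in \eqref{eq2.2}.
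\end{lem}

That \textit{1} implies \textit{2} is due to Nazarov, Treil and Volberg \cite{NTV}. That \textit{3} implies \textit{1} is proved in this generality by Hyt\"onen, Liu, Yang and Yang \cite{HLYY}.

\section{Construction of the set and growth estimates}
\label{sec3}

\subsection{A configuration with prescribed drift}

Let $0<h<1/100$ be a parameter, to be fixed in \S\ref{subsec3.2}. Until then, all constants are independent of $h$. Set
\[
\Lambda:=\big\{(hi,h^{2s}j):i\in\mathbb Z^n,\ j\in\mathbb Z\big\}\cap B(0,1/16),\qquad N:=2\,\#\Lambda\approx h^{-D}.
\]
For a unit vector $e\in\R^n$ define two clouds and their union,
\[
\Lambda_e^\pm:=\Lambda\pm\delta_{1/4}(e,1),\qquad \Lambda_e:=\Lambda_e^+\cup\Lambda_e^-.
\]
The set $\Lambda_e$ consists of $N$ points of $B(0,5/16)$, at mutual distances at least $h$. A ball of radius $r\geq h/2$ contains at most $CNr^D$ of them. As $D>d$, summing over dyadic annuli we get
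\begin{equation}
\label{eq3.1}
\frac1N\sum_{\oq\in\Lambda_e,\ |\op-\oq|\geq h/2}\frac1{|\op-\oq|^d}\lesssim1,\qquad\text{for all }\op\in\R^{n+1}.
\end{equation}
For $\op\in\Lambda_e$ write
\[
\Phi_e(\op):=\frac1N\sum_{\oq\in\Lambda_e\setminus\{\op\}}K(\op-\oq),\qquad
\Psi_e(\op):=\frac1N\sum_{\oq\in\Lambda_e\setminus\{\op\}}H(\op-\oq).
\]

\begin{lem}
\label{lem3.1}
There are constants $0<c_0\leq1\leq C_0$, independent of $h$ and $e$, such that $|\Phi_e|\leq C_0$ and
\[
\frac1N\sum_{\op\in\Lambda_e}\Phi_e(\op)\cdot e\leq-c_0,\qquad
\frac1N\sum_{\op\in\Lambda_e^+}\Psi_e(\op)\cdot e\leq-c_0.
\]
\end{lem}

\begin{proof}
The bound for $|\Phi_e|$ follows from \eqref{eq2.2} and \eqref{eq3.1}. The set $\Lambda$ is invariant under $(x,t)\mapsto(-x,t)$, and $K$ and $H$ are odd in $x$. So in both sums the pairs $\op,\oq$ taken from the same cloud contribute zero in total. If $\op\in\Lambda_e^+$ and $\oq\in\Lambda_e^-$, the point $(x,t):=\op-\oq$ satisfies
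\[
x\cdot e\geq3/8,\qquad |x|\leq1,\qquad 4^{-2s}\leq t\leq1.
\]
Hence $K(\oq-\op)=0$ and $H(\op-\oq)=K(\op-\oq)$, and both sums equal
\[
\frac1{N^2}\sum_{\op\in\Lambda_e^+}\sum_{\oq\in\Lambda_e^-}K(\op-\oq)\cdot e.
\]
By \eqref{eq2.1} and compactness, each of these $N^2/4$ terms is at most $-c(n,s)<0$.
\end{proof}

\subsection{The iteration}
\label{subsec3.2}

Put
\[
\kappa:=\frac{c_0}{100\,C_0^2},\qquad \rho:=N^{-1/d}\approx h^{D/d}.
\]
Observe that $\rho/h\to0$ as $h\to0$. We assume from now on that $200\rho\leq h$.

Consider the rooted tree in which each node has $N$ children. Let $\DD_k$ be its $k$-th generation, and $\DD_j(Q)$ the set of descendants of $Q$ lying $j$ generations below it. A node $Q\in\DD_k$ has \textit{mass} $m_Q:=N^{-k}$. We shall assign to each node a \textit{center} $\oz_Q\in\R^{n+1}$, beginning with the origin for the root. Once the centers of generation $k$ are known, define the \textit{field} at $Q\in\DD_k$ by
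\[
v_Q:=\sum_{Q'\in\DD_k\setminus\{Q\}}m_{Q'}\,K(\oz_Q-\oz_{Q'})\in\R^n,
\]
so that $v_Q=0$ at the root. Provided $|v_Q|<1$, define the \textit{density}, the \textit{radius} and the ball of $Q$ by
\begin{equation}
\label{eq3.2}
\theta_Q:=\kappa\,(1-|v_Q|),\qquad \ell_Q:=(m_Q/\theta_Q)^{1/d},\qquad B_Q:=B(\oz_Q,\ell_Q).
\end{equation}
Choose a unit vector $e_Q$ with $v_Q=|v_Q|e_Q$. The centers of the children of $Q$ are the $N$ points
\[
\oz_R:=\oz_Q+\delta_{\ell_Q}(\op_R),\qquad \op_R\in\Lambda_{e_Q}.
\]

We have to check that the process never stops. Let us say that generation $k$ is \textit{good} if $|v_Q|<1$ for all nodes of generation at most $k$, and
\begin{equation}
\label{eq3.3}
\theta_Q/2\leq\theta_R\leq2\theta_Q
\end{equation}
whenever $R$ is one of these nodes and $Q$ is its parent. Since $\ell_R/\ell_Q=\rho\,(\theta_Q/\theta_R)^{1/d}$, this gives
\begin{equation}
\label{eq3.4}
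\rho\,\ell_Q/2\leq\ell_R\leq2\rho\,\ell_Q\leq h\ell_Q/100.
\end{equation}
Therefore the balls $10B_R$, $R\in\DD_1(Q)$, are disjoint and contained in $\frac12B_Q$. By induction, the balls $10B_Q$ of a good generation are pairwise disjoint.

For different $Q,Q'\in\DD_k$, denote by $\osc_L(Q,Q')$ the diameter of the set of values $L(\ox-\oy)$ with $\ox\in5B_Q$ and $\oy\in B_{Q'}$.

\begin{lem}
\label{lem3.2}
There is $C_1$, independent of $h$, such that the following holds with $\varepsilon:=C_1\rho/h$. If generation $k$ is good, $Q\in\DD_k$ and $L\in\{K,\wK,H\}$, then
\[
\sum_{Q'\in\DD_k\setminus\{Q\}}m_{Q'}\osc_L(Q,Q')\leq\varepsilon\,\theta_Q.
\]
\end{lem}

\begin{proof}
Let $Q_0,\ldots,Q_k=Q$ be the path from the root to $Q$. Each $Q'\neq Q$ equals or descends from a unique sibling $R$ of some $Q_j$, with $1\leq j\leq k$. Write $\ell:=\ell_{Q_{j-1}}$ and $r_R:=|\oz_R-\oz_{Q_j}|\geq h\ell$. By \eqref{eq3.4}, the radii of $Q$ and $Q'$ are at most $(2\rho)^{k-j+1}\ell$. Moreover $5B_Q\subset5B_{Q_j}$ and $B_{Q'}\subset B_R$. So the points $\ox-\oy$ under consideration have norm at least $r_R/2$, and any two of them are at distance at most $12(2\rho)^{k-j+1}\ell\leq r_R/4$. By \eqref{eq2.2},
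\[
\osc_L(Q,Q')\lesssim\frac{(2\rho)^{k-j+1}\ell}{r_R^{d+1}}\leq\frac{(2\rho)^{k-j+1}}{h\,r_R^{d}}.
\]
The nodes $Q'$ corresponding to a given $R$ have total mass $m_R$. By \eqref{eq3.1} and \eqref{eq3.3}, the sum over the siblings of $Q_j$ satisfies
\[
\sum_R\frac{m_R}{r_R^d}\lesssim\theta_{Q_{j-1}}\leq2^{k-j+1}\theta_Q.
\]
The sum in the statement is thus at most $Ch^{-1}\theta_Q\sum_{i\geq1}(4\rho)^i\lesssim(\rho/h)\,\theta_Q$.
\end{proof}

We now fix $h$, depending only on $n$ and $s$, so small that $200\rho\leq h$ and $\varepsilon\leq c_0/8$.

\begin{lem}
\label{lem3.3}
All generations are good. For every node $Q$ and every child $R$ of $Q$,
\begin{equation}
\label{eq3.5}
\big|v_R-v_Q-\theta_Q\Phi_{e_Q}(\op_R)\big|\leq\varepsilon\,\theta_Q.
\end{equation}
\end{lem}

\begin{proof}
Generation $0$ is good. Assume that generation $k$ is good and let $Q\in\DD_k$. By homogeneity, the siblings of $R$ contribute exactly $\theta_Q\Phi_{e_Q}(\op_R)$ to $v_R$. The children of any other $Q'\in\DD_k$ have total mass $m_{Q'}$ and centers in $B_{Q'}$, while $\oz_R\in B_Q$. So their contribution differs from $m_{Q'}K(\oz_Q-\oz_{Q'})$ by at most $m_{Q'}\osc_K(Q,Q')$. Lemma \ref{lem3.2} yields \eqref{eq3.5}. In particular,
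\begin{equation}
\label{eq3.6}
|v_R-v_Q|\leq2C_0\theta_Q=2C_0\kappa\,(1-|v_Q|)\leq\tfrac12(1-|v_Q|).
\end{equation}
Hence $|v_R|<1$ and \eqref{eq3.3} holds, so generation $k+1$ is good.
\end{proof}

\begin{defn}
\label{def3.1}
We set
\[
E:=\bigcap_{k\geq0}\ \bigcup_{Q\in\DD_k}B_Q,
\]
and let $\omega$ be the probability measure on $E$ with $\omega(B_Q)=m_Q$ for every node $Q$.
\end{defn}

Notice that $E\cap10B_Q=E\cap B_Q$, and that the radii tend to zero uniformly by \eqref{eq3.4}.

\subsection{Estimates for the size of \texorpdfstring{$E$}{E}}

Write
\[
V_Q:=\frac1{1-|v_Q|}=\frac\kappa{\theta_Q}.
\]
The next lemma is the central point of the construction. It is a drift inequality of the type used in Foster's criterion for the recurrence of Markov chains \cite{Fo}.

\begin{lem}
\label{lem3.4}
Let $\beta:=c_0\kappa/2$ and $M:=4/\beta$. For every node $Q$ and every $j\geq0$,
\[
\frac1{N^j}\sum_{R\in\DD_j(Q)}V_R\leq(1-\beta)^j\,V_Q+M.
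\]
\end{lem}

\begin{proof}
By iteration, it is enough to prove that
\begin{equation}
\label{eq3.7}
\frac1N\sum_{R\in\DD_1(Q)}V_R\leq(1-\beta)V_Q+4.
\end{equation}
If $|v_Q|<1/2$, then $V_R\leq2V_Q\leq4$ by \eqref{eq3.3}. So assume $|v_Q|\geq1/2$, and put $w_R:=v_R-v_Q$. By the concavity of the square root,
\[
|v_R|\leq|v_Q|+e_Q\cdot w_R+\frac{|w_R|^2}{2|v_Q|}\leq|v_Q|+e_Q\cdot w_R+|w_R|^2.
\]
In other words, $1-|v_R|\geq(1-|v_Q|)(1-\xi_R)$, where $\xi_R:=V_Q\big(e_Q\cdot w_R+|w_R|^2\big)$. Using \eqref{eq3.6} together with $V_Q\theta_Q=\kappa$ and $\theta_Q\leq\kappa$, we find
\[
V_Q|w_R|^2\leq4C_0^2\kappa^2,\qquad|\xi_R|\leq4C_0\kappa\leq1/2.
\]
By \eqref{eq3.5} and Lemma \ref{lem3.1},
\[
\frac1N\sum_{R\in\DD_1(Q)}\xi_R\leq-(c_0-\varepsilon)\kappa+4C_0^2\kappa^2.
\]
Since $(1-\xi)^{-1}\leq1+\xi+2\xi^2$ for $|\xi|\leq1/2$, we conclude that
\[
\frac1N\sum_{R\in\DD_1(Q)}V_R\leq V_Q\Big(1-\frac78c_0\kappa+36C_0^2\kappa^2\Big)\leq(1-\beta)V_Q,
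\]
by the choice of $\kappa$. This proves \eqref{eq3.7}.
\end{proof}

As $\ell_R^d=m_RV_R/\kappa$, the lemma implies that, for every node $Q$,
\begin{equation}
\label{eq3.8}
\limsup_{j\to\infty}\sum_{R\in\DD_j(Q)}\ell_R^d\leq\frac M\kappa\,m_Q.
\end{equation}

\begin{thm}
\label{thm3.5}
The set $E$ is uniformly disconnected, $\omega$ has $d$-growth, and $0<\HH(E)<\infty$.
\end{thm}

\begin{proof}
Let $\ox\in E$ and $0<r\leq\operatorname{diam}E$. Take the first node $Q$ with $\ox\in B_Q$ and $2\ell_Q\leq r$. It is not the root, so $\ell_Q\geq\rho r/4$ by \eqref{eq3.4}. The set $E\cap B_Q$ lies in $B(\ox,r)$ and is at distance at least $\ell_Q$ from the rest of $E$. Hence $E$ is uniformly disconnected.

For the growth it suffices to consider balls $B=B(\ox,r)$ with $\ox\in E$. If $r$ is at least the radius $\kappa^{-1/d}$ of the root, then $\omega(B)\leq1\leq\kappa r^d$. Otherwise there are a node $Q$ and a child $R$ with $\ox\in B_R$ and $\ell_R\leq r<\ell_Q$. Then $B\cap E\subset B_Q$. If $r\leq h\ell_Q/2$, the ball $B$ meets the ball of no other child, and so $\omega(B)\leq m_R=\theta_R\ell_R^d\leq\kappa r^d$. If $r>h\ell_Q/2$, it meets at most $CN(r/\ell_Q)^D$ of these balls, whence
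\[
\omega(B)\lesssim m_Q\,(r/\ell_Q)^D\leq\theta_Q\,r^d\leq\kappa r^d.
\]
The growth of $\omega$ gives $\HH(E)>0$. Finally, \eqref{eq3.8} applied to the root gives $\HH(E)<\infty$.
\end{proof}

\section{Potentials of measures supported on \texorpdfstring{$E$}{E}}
\label{sec4}

\subsection{Estimates for \texorpdfstring{$K\ast\omega$}{the potential}}

\begin{thm}
\label{thm4.1}
We have $\|K\ast\omega\|_\infty\lesssim1$. Consequently $\Gam(E)>0$, and $E$ is not removable.
\end{thm}

\begin{proof}
Since $E$ has zero Lebesgue measure, we may take $\ox\notin E$. The nodes with $\ox\in2B_Q$ form a finite chain. Let $Q$ be the last one, or the root if there is none. By Lemma \ref{lem3.2},
\[
\bigg|\int_{E\setminus B_Q}K(\ox-\oy)\dd\omega(\oy)\bigg|\leq|v_Q|+\varepsilon\theta_Q\leq2,
\]
the integral being zero for the root.

For each child $R$ of $Q$ we have $\ox\notin2B_R$, and therefore $|\ox-\oy|\geq|\ox-\oz_R|/2\geq\ell_R$ for all $\oy\in B_R$. At most one child satisfies $|\ox-\oz_R|<h\ell_Q/2$, and for this child $m_R/\ell_R^d=\theta_R\leq\kappa$. For the remaining ones we use \eqref{eq3.1}, obtaining
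\[
\int_{B_Q}|K(\ox-\oy)|\dd\omega(\oy)\lesssim\kappa+\theta_Q\leq2\kappa.
\]
So $K\ast\omega$ is bounded. By Theorem \ref{thm3.5} and Lemma \ref{lem2.1}, a positive multiple of $\omega$ satisfies \eqref{eq1.1}.
\end{proof}

\subsection{Estimates for the adjoint potentials}

For a kernel $L$, a signed measure $\nu$ on $E$ and a node $Q$, consider the average over $B_Q$ of the exterior field,
\[
L_Q\nu:=\frac1{m_Q}\int_{B_Q}\int_{E\setminus B_Q}L(\ox-\oy)\dd\nu(\oy)\dd\omega(\ox).
\]
By Lemma \ref{lem3.2},
\begin{equation}
\label{eq4.1}
|K_Q\omega|\leq|v_Q|+\varepsilon\theta_Q\leq2.
\end{equation}
The averages $a_Q:=H_Q\omega$ behave differently. As $H$ is antisymmetric they form a martingale, an observation used for general antisymmetric kernels by Mattila and Verdera \cite{MV}.

\begin{lem}
\label{lem4.2}
For every node $Q$ and every $j\geq1$,
\[
\frac1{N^j}\sum_{R\in\DD_j(Q)}|a_R-a_Q|^2\geq\frac{c_0^2\kappa^2}{4(V_Q+M)^2}\,j.
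\]
\end{lem}

\begin{proof}
For a child $R$ of $Q$, split $a_R=a_R'+a_R''$, according to whether $\oy\notin B_Q$ or $\oy\in B_Q\setminus B_R$. The mean of $a_R'$ over the children is $a_Q$, and the mean of $a_R''$ is zero by antisymmetry. This is the martingale property.

Lemma \ref{lem3.2}, applied to $Q$ and to $R$, gives
\[
|a_R'-a_Q|\leq\varepsilon\theta_Q,\qquad\big|a_R''-\theta_Q\Psi_{e_Q}(\op_R)\big|\leq\varepsilon\theta_R\leq2\varepsilon\theta_Q.
\]
Keeping only the children with $\op_R\in\Lambda_{e_Q}^+$ and using Lemma \ref{lem3.1}, we get
\[
\bigg(\frac1N\sum_{R\in\DD_1(Q)}|a_R-a_Q|^2\bigg)^{1/2}\geq\frac1N\sum_{R\in\DD_1(Q)}|a_R-a_Q|\geq(c_0-3\varepsilon)\theta_Q\geq\frac{c_0\kappa}{2V_Q}.
\]
This holds at every node. By the orthogonality of martingale differences,
\[
\frac1{N^j}\sum_{R\in\DD_j(Q)}|a_R-a_Q|^2\geq\frac{c_0^2\kappa^2}4\sum_{i=0}^{j-1}\frac1{N^i}\sum_{R\in\DD_i(Q)}V_R^{-2}.
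\]
By Jensen's inequality and Lemma \ref{lem3.4}, each of the last $j$ averages is at least $(V_Q+M)^{-2}$.
\end{proof}

\begin{thm}
\label{thm4.3}
The set $E$ is removable for the adjoint equation.
\end{thm}

\begin{proof}
Let $T$ be a distribution supported on $E$ whose reflection in time satisfies \eqref{eq1.1}. We have to show that $T=0$. We know that $\|\wK\ast T\|_\infty\leq1$. By Lemma \ref{lem2.1}, $T$ is a signed measure. The same lemma, with a test function equal to $1$ on $B_R$ and supported on $2B_R$, gives $|T(B_R)|\lesssim\ell_R^d$ for every node $R$. Summing over $R\in\DD_j(Q)$ and using \eqref{eq3.8}, we obtain $|T(B_Q)|\lesssim m_Q$ for every $Q$. Hence $T=b\,\omega$ with $\|b\|_{L^\infty(\omega)}\lesssim1$.

Given $Q$, choose $\ox\in5B_Q\setminus2B_Q$. Then $\ox\notin E$, so $\wK\ast T$ is continuous near $\ox$ and $|\wK\ast T(\ox)|\leq1$. The part of $T$ carried by $B_Q$ contributes at most $C\theta_Q$ to this value. By Lemma \ref{lem3.2}, the contribution of the rest differs from $\wK_QT$ by at most $C\theta_Q$. Therefore
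\begin{equation}
\label{eq4.2}
|\wK_QT|\lesssim1\qquad\text{for every node }Q.
\end{equation}

Suppose that $T\neq0$. For $\ox\in E$ let $Q_k(\ox)$ be the node of generation $k$ whose ball contains $\ox$. By Lemma \ref{lem3.4} and Fatou's lemma, $\liminf_kV_{Q_k(\ox)}<\infty$ for $\omega$-almost every $\ox$. Combining this with the martingale convergence theorem, we find numbers $b_0\neq0$ and $A<\infty$, and a sequence of nodes $Q$ along which
\[
V_Q\leq A,\qquad\eta_Q:=\frac1{m_Q}\int_{B_Q}|b-b_0|\dd\omega\longrightarrow0.
\]
Let $\nu:=(b-b_0)\,\omega$ and $R\in\DD_j(Q)$. We estimate $\wK_R\nu-\wK_Q\nu$ by applying Lemma \ref{lem3.2} to the part of $\nu$ outside $B_Q$, and the size bound in \eqref{eq2.2} to the part in $B_Q\setminus B_R$. As $\ell_R\geq(\rho/2)^j\ell_Q$, this gives
\[
|\wK_R\nu-\wK_Q\nu|\lesssim1+\frac{|\nu|(B_Q)}{\ell_R^d}\leq1+(2/\rho)^{jd}\,\eta_Q.
\]
Now $b_0a_Q=b_0K_Q\omega+\wK_QT-\wK_Q\nu$, and the same identity holds for $R$. By \eqref{eq4.1} and \eqref{eq4.2},
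\[
|b_0|\,|a_R-a_Q|\lesssim1+(2/\rho)^{jd}\,\eta_Q,\qquad R\in\DD_j(Q).
\]
Insert this in Lemma \ref{lem4.2}, and let $Q$ run through our sequence with $j$ fixed. We obtain
\[
|b_0|\sqrt j\lesssim A+M.
\]
This is impossible for large $j$, so $T=0$.
\end{proof}

\section{The Lipschitz caloric capacity}
\label{sec5}

In this section sets and measures are arbitrary. The letter $g$ will denote a continuous, compactly supported function from $\R^{n+1}$ to $\R^n$, and $\|g\|_1$ its $L^1$ norm with respect to Lebesgue measure. Define
\[
Sg(\oy):=\int K(\ox-\oy)\cdot g(\ox)\dd\ox.
\]
This function is continuous and vanishes at infinity. For any finite measure $\sigma$,
\begin{equation}
\label{eq5.1}
\int Sg\dd\sigma=\int(K\ast\sigma)\cdot g\dd\ox.
\end{equation}

\subsection{Reduction to positive measures}

To bound $\Gam$ from above we replace a potential by its least supercaloric majorant. The proof combines the classical construction of reduced functions with the Lewy--Stampacchia inequality. For bounded solutions, the passage to positive measures is carried out in \cite{MAP} by means of equilibrium potentials.

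\begin{lem}
\label{lem5.1}
Let $T$ be a distribution supported on a compact set $F$, with $\|K\ast T\|_\infty\leq1$. Then there is a measure $\sigma$ on $F$ with $\sigma(F)=|\langle T,1\rangle|$ and $\|K\ast\sigma\|_\infty\leq1$. In particular,
\begin{equation}
\label{eq5.2}
\Gam(F)\leq\|g\|_1\qquad\text{whenever }Sg\geq1\text{ on }F.
\end{equation}
\end{lem}

\begin{proof}
We may assume $\langle T,1\rangle>0$. Let $\psi\in\mathcal C_c^\infty$ be the convolution of $T$ with a smooth probability density supported near the origin, and let $f:=P_s\ast\psi$. This function is bounded and $1$-Lipschitz in $x$. Choose $t_0$ such that $\psi$, and hence $f$, vanishes for $t\leq t_0$.

For $\lambda>0$ put $G_\lambda:=e^{-\lambda t}P_s$. The functions $\lambda G_\lambda$ are probability densities on $\R^{n+1}$ and form an approximate identity as $\lambda\to\infty$. By the semigroup property,
\begin{equation}
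\label{eq5.3}
P_s=G_\lambda+\lambda G_\lambda\ast P_s.
\end{equation}
Define $u_0:=0$ and $u_{j+1}:=\lambda G_\lambda\ast\max\{f,u_j\}$. By induction, these functions increase with $j$, are bounded by $\|f\|_\infty$, are $1$-Lipschitz in $x$ and vanish for $t\leq t_0$. Their limit $u$ has the last three properties, and
\[
u=\lambda G_\lambda\ast\max\{f,u\}=\lambda G_\lambda\ast u+G_\lambda\ast\sigma_\lambda,\qquad\text{where }\sigma_\lambda:=\lambda(f-u)_+.
\]
By \eqref{eq5.3}, the function $w:=u-P_s\ast\sigma_\lambda$ satisfies $w=\lambda G_\lambda\ast w$. It vanishes for $t\leq t_0$. For any $t_1>t_0$, the supremum of $|w|$ over $\{t\leq t_1\}$ is finite and at most $1-e^{-\lambda(t_1-t_0)}$ times itself. So $u=P_s\ast\sigma_\lambda$. Again by \eqref{eq5.3}, $u\geq\lambda G_\lambda\ast f=f-G_\lambda\ast\psi$. Therefore
\[
0\leq\sigma_\lambda\leq\lambda G_\lambda\ast\psi_+,\qquad P_s\ast\sigma_\lambda\geq f-\|\psi\|_\infty/\lambda.
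\]

Along a sequence $\lambda\to\infty$, the functions $\sigma_\lambda$ converge weak-$\ast$ in $L^\infty$ to some $\sigma_\psi$ with $0\leq\sigma_\psi\leq\psi_+$. Their potentials converge pointwise, because $P_s(\ox-\cdot)$ is integrable on $\{t\geq t_0\}$. Thus $P_s\ast\sigma_\psi$ is $1$-Lipschitz in $x$, and $P_s\ast\sigma_\psi\geq P_s\ast\psi$. Integrating this inequality in $x$ at a large time,
\[
\int\sigma_\psi\dd\ox\geq\int\psi\dd\ox=\langle T,1\rangle.
\]
Multiply $\sigma_\psi$ by a factor at most $1$ so that its integral equals $\langle T,1\rangle$, and let the support of the mollifier shrink to the origin. Any weak limit $\sigma$ is a measure on $F$ of mass $\langle T,1\rangle$, and $\|K\ast\sigma\|_\infty\leq1$ by \eqref{eq5.1}.

Finally, if $Sg\geq1$ on $F$, then $\sigma(F)\leq\int Sg\dd\sigma\leq\|g\|_1$. This gives \eqref{eq5.2}.
\end{proof}

\subsection{A capacitary description of Calder\'on--Zygmund measures}

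\begin{thm}
\label{thm5.2}
For a finite measure $\mu$ with compact support, the following are equivalent:
\begin{enumerate}
\item[1.] $\mu$ is a Calder\'on--Zygmund measure.
\item[2.] There is $C$ such that $\mu(\{|Sg|>1\})\leq C\|g\|_1$ for all $g$.
\item[3.] There is $C$ such that $\mu(F)\leq C\,\Gam(F)$ for all compact sets $F$.
\end{enumerate}
\end{thm}

\begin{proof}
Let us first check that \textit{2} forces $d$-growth. Fix a unit vector $e\in\R^n$. By \eqref{eq2.1} there is $c>0$ such that $-K\cdot e\geq c$ on $B((e,1),2c)$. Given a ball $B(\oy,r)$, take $g=-\phi\,e$, where $\phi\geq0$ is supported on $B(\oy+\delta_{r/c}(e,1),r)$ and has integral $2c^{-d-1}r^d$. By homogeneity $Sg\geq2$ on $B(\oy,r)$, and so $\mu(B(\oy,r))\lesssim Cr^d$.

We prove next the equivalence of \textit{1} and \textit{2}, for which we may now assume that $\mu$ has $d$-growth. Let $\varphi$ be an even, smooth probability density supported on $B(0,1)$. Put $\varphi_r:=r^{-D}\varphi\circ\delta_{1/r}$ and $K_r:=K\ast\varphi_r$. The kernels $K_r$ are bounded and continuous, satisfy \eqref{eq2.2} uniformly in $r$, and
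\[
\big|K_r(\ox)-K(\ox)\chi_{\{|\ox|>r\}}\big|\lesssim\frac r{(r+|\ox|)^{d+1}}.
\]
By Schur's test, the right-hand side defines operators that are uniformly bounded in $L^2(\mu)$. Taking transposes, we see that \textit{1} is equivalent to the uniform boundedness in $L^2(\mu)$ of the operators $f\mapsto S_r(f\mu)$, where for an $\R^n$-valued measure $\nu$ with compact support
\[
S_r\nu(\oy):=\int K_r(\ox-\oy)\cdot\dd\nu(\ox)=S(\varphi_r\ast\nu)(\oy).
\]
If \textit{2} holds, then $\mu(\{|S_r\nu|>1\})\leq C\|\nu\|$, and Lemma \ref{lem2.2}, applied to each component, gives \textit{1}. Conversely, if \textit{1} holds, Lemma \ref{lem2.2} gives this weak type inequality uniformly in $r$. Taking $\nu=g\dd\ox$ and letting $r\to0$, we get \textit{2}.

That \textit{3} implies \textit{2} follows from \eqref{eq5.2}, applied to the compact sets $\{Sg\geq1\}$ and $\{S(-g)\geq1\}$.

To deduce \textit{3} from \textit{2} we use the duality argument of Davie and {\O}ksendal \cite{DO}. Let $\mu(F)>0$, and consider the convex, weak-$\ast$ compact set
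\[
\mathcal B:=\Big\{b\in L^\infty(\mu):\ 0\leq b\leq\chi_F,\ \int b\dd\mu\geq\mu(F)/2\Big\}.
\]
If $\|g\|_1\leq1$, the characteristic function $b$ of $F\cap\{|Sg|\leq2C/\mu(F)\}$ belongs to $\mathcal B$ by \textit{2}, and $\int b\,Sg\dd\mu\leq2C$. By the minimax theorem, a single $b\in\mathcal B$ satisfies this inequality for all such $g$. By \eqref{eq5.1}, $\|K\ast(b\mu)\|_\infty\leq2C$. Since $b\mu\leq\mu$ has $d$-growth, Lemma \ref{lem2.1} shows that $\Gam(F)\gtrsim_\mu\mu(F)$.
\end{proof}

\subsection{Removability up to null sets}

We can now prove the second theorem of the introduction.

\begin{thm}
\label{thm5.3}
A finite measure $\mu$ with compact support is concentrated on a countable union of removable compact sets if and only if no restriction $\mu|_A\neq0$ to a Borel set is a Calder\'on--Zygmund measure. The same is true for the adjoint equation.
\end{thm}

\begin{proof}
Since $\wK(\ox)=-K(-\ox)$, reflection in time turns the caloric Riesz transform into minus its transpose. So it preserves the class of Calder\'on--Zygmund measures, and the last assertion follows from the first.

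If $\mu|_A\neq0$ is a Calder\'on--Zygmund measure, it vanishes on every removable compact set by Theorem \ref{thm5.2}. Then $\mu$ is not concentrated on countably many of them.

Assume conversely that there is no such $A$, and that $\mu$ has total mass $1$. Thus condition \textit{2} of Theorem \ref{thm5.2} fails for every non-zero restriction of $\mu$.

\textit{Step 1. For every Borel set $A$ and every $\eta>0$ there is $g$ with}
\[
\|g\|_1\leq\eta,\qquad\mu(A\cap\{Sg>1\})\geq\mu(A)/5.
\]
We use the exhaustion and randomization argument behind Nikishin's theorem \cite{Ni}. By assumption, every Borel set of positive measure contains a Borel set $A'$ with $\mu(A')>0$ for which there is $g'$ satisfying
\[
|Sg'|>1\ \text{ on }A',\qquad\|g'\|_1\leq\eta\,\mu(A').
\]
A maximal disjoint family of such subsets of $A$ is countable and covers almost all of $A$. Select finitely many of them, $A_1,\ldots,A_m$, of total measure at least $4\mu(A)/5$, with corresponding functions $g_1,\ldots,g_m$. Let $g:=\sum_i\pm g_i$, with independent, uniformly distributed signs. Then $\|g\|_1\leq\eta$.

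Fix $\oy\in A_i$. Whatever the other signs are, at least one choice of the $i$-th sign gives $|Sg(\oy)|>1$. As $Sg(\oy)$ is symmetrically distributed, we have $Sg(\oy)>1$ with probability at least $1/4$. So the expected measure of $A\cap\{Sg>1\}$ is at least $\mu(A)/5$, and some choice of signs does the job.

\textit{Step 2. The number}
\[
\tau:=\inf_{\eta>0}\ \sup_{\|g\|_1\leq\eta}\mu(\{Sg>1\})
\]
\textit{equals $1$.} Fix $\eta,\zeta>0$. Choose $g$ with $\|g\|_1\leq\eta/2$ and a compact set $F_1\subset\{Sg>1\}$ with $\mu(F_1)\geq\tau-\zeta$. Choose also a compact set $F_2$, disjoint from $F_1$, with $\mu(F_1\cup F_2)\geq1-\zeta$. By Step 1 and linearity, there are functions $g_j$ with $\|g_j\|_1\to0$ such that
\[
Sg_j>2+\|Sg\|_\infty\quad\text{on a set }A_j\subset F_2\text{ with }\mu(A_j)\geq\mu(F_2)/5.
\]
Let $0\leq\phi\leq1$ be continuous, equal to $0$ near $F_1$ and to $1$ near $F_2$. As $K$ is bounded away from the origin, $S(\phi g_j)\to0$ uniformly on $F_1$, and $S((1-\phi)g_j)\to0$ uniformly on $F_2$. Hence, for large $j$, we have $\|g+\phi g_j\|_1\leq\eta$ and $S(g+\phi g_j)>1$ on $F_1\cup A_j$. The measure of this set is at least
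\[
\mu(F_1)+\frac15\mu(F_2)\geq\frac45(\tau-\zeta)+\frac15(1-\zeta).
\]
Since $\eta$ and $\zeta$ are arbitrary, $\tau\geq\frac45\tau+\frac15$, that is, $\tau=1$.

\textit{Step 3.} By Step 2 there are $g_k$ with $\|g_k\|_1\leq2^{-k}$ and $\mu(\{Sg_k>1\})\geq1-2^{-k}$. The sets
\[
F_j:=\bigcap_{k\geq j}\{Sg_k\geq1\}
\]
are compact, and $\mu(F_j)\geq1-2^{1-j}$. By \eqref{eq5.2}, $\Gam(F_j)\leq2^{-k}$ for all $k\geq j$. So each $F_j$ is removable, and $\mu$ is concentrated on their union.
\end{proof}

\subsection{Proof of the main theorem and its corollary}

Let $E$ be the set of Definition \ref{def3.1}. By Theorem \ref{thm3.5} it is uniformly disconnected and has positive and finite measure $\HH$. Statements \textit{1} and \textit{2} of the main theorem are Theorems \ref{thm4.1} and \ref{thm4.3}.

For statement \textit{3}, let $\mu$ be a finite measure on $E$. It is concentrated on a single compact set that is removable for the adjoint equation, namely $E$. By Theorem \ref{thm5.3} for the adjoint equation, no non-zero restriction of $\mu$ is a Calder\'on--Zygmund measure. By the same theorem for $\Theta^s$, the measure $\mu$ is concentrated on countably many removable compact sets. Their intersections with $E$ are still removable, and the proof is complete.

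We turn to the corollary. Suppose that a family $\mathcal R$ as in its statement exists, and let $\Sigma\in\mathcal R$. Every removable compact subset of $E$ meets $\Sigma$ in an $\HH$-null set. Countably many of these subsets cover $\HH$-almost all of $E$, so $\HH(E\cap\Sigma)=0$. As $\Sigma$ is arbitrary, $E$ would be removable, which is false.

Suppose now that a family $\mathcal M$ exists. Since $E$ is not removable, $\sigma(E)>0$ for some $\sigma\in\mathcal M$. Statement \textit{3}, applied to $\sigma|_E$, provides a removable compact set $F\subset E$ with $\sigma(F)>0$. This is again a contradiction. \qed

\begin{rem}
For $s=1$, compact subsets of positive measure of a regular Lip$(1,1/2)$ graph are not removable \cite{MPT}. So statement \textit{3} shows in particular that $E$ meets every such graph in a null set. This is the definition of pure unrectifiability suggested in \cite{MPT}.
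\end{rem}

\end{document}
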